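\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fF}{\mathfrak{F}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Syzygies of Matroid Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound all syzygies of the toric ring of a matroid, of a discrete polymatroid,
and of a marginal independence model whose simplicial complex is a matroid.
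Over every field, the minimal $i$-th syzygies have degree at most $4i-1$,
whatever the rank, the ground set and the state spaces.
It follows that, for all $c\ge 4$, the $c$-th dilate of every integral generalized
permutohedron is Koszul and satisfies Green's property $N_c$.
The proof combines an exchange theorem for sums of bases with a general vanishing
theorem for the Koszul homology of semigroup ideals.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite set $E$ and a submodular function $f:2^E\to\ZZ$ with $f(\emptyset)=0$.
For $x\in\RR^E$ we abbreviate $x(X)=\sum_{a\in X}x_a$. The polytope
\[
P\;=\;P(f)\;=\;\bigl\{\,x\in\RR^E\,:\,x(X)\le f(X)\ \text{for all } X\subseteq E,\ \ x(E)=f(E)\,\bigr\}
\]
is an \emph{integral generalized permutohedron}. We call its lattice points \emph{bases},
and we write $\cB$ for the set of bases. Up to translation, these sets are the base sets of
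discrete polymatroids \cite{HH}. If $f$ is the rank function of a matroid, then $P$ is its base polytope.

Let $\KK$ be any field, and let $\Gamma\subset\ZZ^E\times\ZZ$ be the semigroup generated by the
vectors $(B,1)$ with $B\in\cB$. The \emph{base ring} $R_P=\KK[\Gamma]$ is the quotient of the
polynomial ring $S=\KK[x_B:B\in\cB]$ by the toric ideal of $P$. We study the numbers
\[
t_i(R_P)\;=\;\sup\,\{\,k\,:\,\Tor^S_i(R_P,\KK)_k\neq 0\,\}.
\]
Thus $t_1$ is the largest degree of a minimal generator of the toric ideal, $t_2$ is the largest
degree of a minimal relation among the generators, and so on.

These rings arise in algebraic statistics. Let $\Sigma$ be a simplicial complex on $\{1,\ldots,n\}$.
The marginal independence model $\mathcal{M}_\Sigma$ consists of the
$d_1\times\cdots\times d_n$ tensors whose marginals on the faces of $\Sigma$ have rank one.
Boege, Petrovi\'c and Sturmfels \cite{BPS}, building on work of Kirkup and Sullivant, showed that
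it is toric in M\"obius coordinates. For general $\Sigma$ they found minimal generators of unbounded
degree. If $\Sigma$ consists of the independent sets of a matroid, then we speak of a
\emph{matroid model}. Its ideal is the toric ideal of a polytope $P(f)$.

\begin{example}[$3$-cycle]\label{ex:cycle}
Pairwise independence of three random variables is the model of the uniform matroid $U_{2,3}$.
For binary states, the ideal is generated by five Pfaffians, and $(t_1,t_2,t_3)=(2,3,5)$.
For ternary states, the Betti diagram in \cite[Example 1]{BPS} gives
\[
(t_1,\ldots,t_{12})\;=\;(2,3,5,6,7,9,10,11,12,13,14,15).
\]
The resolution grows longer as the state spaces grow. One would like to know whether a
fixed column of the Betti diagram can reach ever higher degrees. \hfill$\triangle$
\end{example}

Our main result says that this does not happen for any family of matroids.

\begin{theorem}\label{thm:main}
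For every integral generalized permutohedron $P$ and every field $\KK$,
\[
t_i(R_P)\;\le\;4i-1\qquad\text{for all } i\ge 1 .
\]
\end{theorem}

A standard graded algebra is \emph{Koszul} if its residue field has a linear free resolution.
It satisfies \emph{property $N_p$} if $t_i\le i+1$ for $1\le i\le p$.

\begin{corollary}\label{cor:koszul}
The Backelin rate of $R_P$ is at most $4$. For every integer $c\ge4$, the ring $R_{cP}$
is Koszul and satisfies property $N_c$.
\end{corollary}

The background is a series of questions on the equations of matroids. White \cite{Whi}
conjectured that the toric ideal of a matroid is generated by quadrics, and even by those that
come from symmetric exchanges. The conjecture of \cite[Section 4]{BPS} that binary matroid models are
defined by quadrics is equivalent to the first assertion \cite[Theorem 18.1]{Erc}. Herzog and Hibi
\cite{HH} asked whether base rings are Koszul, and whether they have quadratic Gr\"obner bases.
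Two of these statements were recently refuted. Symmetric exchanges do not suffice \cite{Lar},
and the Fano matroid has no quadratic Gr\"obner basis \cite{BCLLM,DFMR}. Positive results
for special classes include quadratic generation for graphic matroids \cite{Bla} and for rank at
most five \cite{Erc}, and the Koszul property for transversal polymatroids \cite{Con}.

The bounds for arbitrary matroids that we found in the literature all grow with the rank or the dimension.
Laso\'n \cite{Las} proved $t_i\le (r+3)!\cdot i$ for matroids of rank $r$. Ercan
\cite[Theorem D]{Erc} showed that reverse lexicographic Gr\"obner bases have degree at most
$\binom{r+1}{2}$, and that this is sharp. His result yields $t_i\le\binom{r+1}{2}\cdot i$.
For a general lattice polytope $P$, the ring $R_{cP}$ is Koszul when $c\ge\dim P$ \cite{BGT},
and it satisfies $N_p$ when $c\ge \dim P+p-1$ \cite{HSS}. Theorem~\ref{thm:main} and
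Corollary~\ref{cor:koszul} remove the dependence on rank and dimension from these statements.

A positive answer to the Koszul question would give $t_i\le 2i$; see \cite{ACI}.
So we obtain that consequence unconditionally, up to a factor of two, and we answer the question
itself for all dilates from the fourth on. We do not settle the case $c=1$. Nor do we settle
quadratic generation: for $i=1$ our bound leaves room for cubics.

The plan is the following. Section~\ref{sec2} shows that an exchange which is possible in a sum of
many bases can be confined to two of them. In Section~\ref{sec3} we introduce \emph{price ideals}.
They are generated in degree at most two, and they form a family that is closed under colons.
Section~\ref{sec4} proves a vanishing theorem for any semigroup that has such a family of ideals.
In Section~\ref{sec5} we derive the results on dilates and on matroid models.

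\section{Tight Sets and Exchanges}\label{sec2}

We use three classical facts on submodular functions; see \cite[Chapters 44 and 46]{Sch}.
The third is Frank's sandwich theorem \cite{Fra}.
\begin{enumerate}
\item[(P1)] Every lattice point of $kP=P(kf)$ is a sum of $k$ bases.
\item[(P2)] Let $\emptyset=T_0\subseteq T_1\subseteq\cdots\subseteq T_s=E$. The set of $x\in P$ with
$x(T_j)=f(T_j)$ for all $j$ is the product $P(f_1)\times\cdots\times P(f_s)$, where
$f_j(X)=f(X\cup T_{j-1})-f(T_{j-1})$ for $X\subseteq T_j\setminus T_{j-1}$.
\item[(P3)] Let $g,h:2^E\to\ZZ$ vanish on $\emptyset$, with $g$ submodular, $h$ supermodular and
$h\le g$. Then some $y\in\ZZ^E$ satisfies $h(X)\le y(X)\le g(X)$ for all $X\subseteq E$.
\end{enumerate}

We write an element $v\in\Gamma$ as a vector in $\ZZ^E$, and we denote its degree by $|v|$.
By (P1), the elements of degree $k$ are the lattice points of $kP$. A set $X\subseteq E$ is
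\emph{tight} for $v$ if $v(X)=|v|\,f(X)$. The tight sets of $v$ are closed under union and intersection.
A set is tight for $v+v'$ if and only if it is tight for both $v$ and $v'$. For $a,b\in E$ we define
\[
a\to_v b\quad:\Longleftrightarrow\quad v+e_a-e_b\in |v|P
\quad\Longleftrightarrow\quad\text{every tight set of $v$ that contains $a$ contains $b$.}
\]
This relation is reflexive and transitive, and the tight sets are precisely the sets closed under it.
Hence the smallest tight set containing $X$ is
$\cl_v(X)=\{b: a\to_v b \text{ for some } a\in X\}$. Moreover,
\begin{equation}\label{eq:closure}
\to_{v+v'}\ \text{ is the transitive closure of the union of }\to_v\text{ and }\to_{v'}.
\end{equation}

We record two observations about bases $A$ and $A'$. The first holds because $A(E)=A'(E)$,
and the second follows from (P2).
\begin{enumerate}
\item[(O1)] If $A$ and $A'$ agree outside a set $G$, then they have the same tight sets containing $G$.
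\item[(O2)] Let $T$ be tight for $A$ and $A'$. If they agree on $T$, then $\to_A$ and $\to_{A'}$ agree on $T$.
If they agree on $E\setminus T$, then $\to_A$ and $\to_{A'}$ agree on $E\setminus T$.
\end{enumerate}

Our first lemma is a polymatroid form of Greene's multiple exchange theorem \cite{Gre}.

\begin{lemma}\label{lem:greene}
Let $B,B'$ be bases and $F\subseteq G\subseteq E$, where $F$ is tight for $B$ and $G$ is tight for $B'$.
There are bases $C,C'$ with $C+C'=B+B'$ such that $C$ agrees with $B$ on $F$ and with $B'$ on $E\setminus G$.
\end{lemma}

\begin{proof}
Consider the submodular function $g$ and the supermodular function $h$ given by
\[
g(X)=f\bigl(F\cup(X\cap G)\bigr)-f(F),\qquad h(X)=B'(X\cap G)+B(X\setminus F)-f(X).
\]
Since $F$ is tight for $B$, we have $B(X\setminus F)\le f(X\cup F)-f(F)$. Submodularity for the sets
$X$ and $F\cup(X\cap G)$ now gives
\[
h(X)\;\le\; f(X\cap G)+f(X\cup F)-f(X)-f(F)\;\le\; g(X).
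\]
Choose $y$ as in (P3), and put $M=G\setminus F$. We have $h(E)=g(E)=g(M)=f(G)-f(F)$, so $y(E)=g(M)\ge y(M)$.
Also $y_a\le g(\{a\})=0$ for $a\notin M$. Hence $y$ vanishes outside $M$, and its restriction to $M$
lies in the middle factor of (P2) for the chain $\emptyset\subseteq F\subseteq G\subseteq E$.

Let $C$ equal $B$ on $F$, equal $y$ on $M$, and equal $B'$ on $E\setminus G$. By (P2), this is a base.
The vector $C'=B+B'-C$ satisfies $C'(X)=f(X)+h(X)-y(X)\le f(X)$, with equality for $X=E$.
So $C'$ is a base as well.
\end{proof}

By \eqref{eq:closure}, an exchange in a sum of bases is a chain of exchanges in the summands.
We next show that, after changing the summands, two of them suffice.

\begin{proposition}\label{prop:two}
Let $v\in\Gamma$ with $|v|\ge2$ and $a\to_v b$. Then $v=v_1+v_2$ with $v_1,v_2\in\Gamma$,
where $|v_1|=2$ and $a\to_{v_1}b$.
\end{proposition}

For matroids this is the case $k\ge3$ of the common basis conjecture in \cite[Section 2]{Las}.
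That conjecture is proved for $3k\ge 2r$ in \cite[Theorem 12.1]{Erc}. It fails for $k=2$
by \cite[Theorem 14.1]{Erc}, so we cannot require $|v_1|=1$. Here is a small instance.

\begin{example}[Dual Fano matroid]\label{ex:fano}
Fix $x_0\in\FF_2^3\setminus\{0\}$. Consider the binary matroid of rank four on the seven vectors
$(1,x)$ with $x\in\FF_2^3\setminus\{0\}$ and two more elements $a=(0,x_0)$ and $b=(1,x_0)$.
Let $v$ be the indicator vector of all elements except $a$, with $|v|=2$.
Four of the seven vectors form a basis if and only if the other three, say $I$, come from a basis of $\FF_2^3$.
Let $\lambda$ be the linear form with value $1$ on that basis. Then $I\cup\{a\}$ is a basis if and only if
$\lambda(x_0)=1$, while $I\cup\{b\}$ is a basis if and only if $\lambda(x_0)=0$.
Both cases occur, so $v\in\Gamma$ and $a\to_v b$. They never occur together, so no decomposition of $v$
has a summand $B$ with $a\to_B b$. \hfill$\triangle$
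\end{example}

\begin{proof}[Proof of Proposition \ref{prop:two}]
We may assume $a\ne b$. Write $v=B_1+\cdots+B_k$, and consider the digraph on $E$ whose arcs are the
relations $\to_{B_1},\ldots,\to_{B_k}$. By \eqref{eq:closure} it contains a path from $a$ to $b$.
Fix a shortest path $a=a_0,a_1,\ldots,a_\ell=b$, and let $L_t$ be the set of elements at distance at most $t$ from $a$.
The path and the sets $L_t$ remain fixed while we change the summands.

A base $A$ \emph{carries step $t$} if $a_{t-1}\to_A a_t$. It is \emph{$t$-adapted} if it has a tight set $T$
with $L_{t-1}\subseteq T\subseteq L_t$. Each $B_i$ is $t$-adapted for all $t\ge1$, with $T=\cl_{B_i}(L_{t-1})$.
Suppose that $A$ is $t$-adapted, with tight set $T$. Since $a_s\notin L_t$ for $s>t$, we have:
\begin{enumerate}
\item[($*$)] If $A$ carries step $t$, then $a_0,\ldots,a_t\in T$.
If $A$ carries a step $s>t$, then $a_{s-1},a_s\notin T$.
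In particular, $A$ does not carry both step $t$ and step $t+1$.
\end{enumerate}
We claim that, for $j=1,\ldots,\ell$, there is a decomposition of $v$ into $k$ bases, with two
designated summands $A_j$ and $A_{j-1}$ in different positions, such that
\begin{enumerate}
\item[(i)] $A_j$ carries the steps $j,j-2,\ldots$, and $A_{j-1}$ carries the steps $j-1,j-3,\ldots$;
\item[(ii)] every step $t>j$ is carried by some summand;
\item[(iii)] every summand is $t$-adapted for all $t\ge j$;
\item[(iv)] $A_{j-1}$ has a tight set $F\subseteq L_{j-1}$ containing both ends of each of the steps $j-1,j-3,\ldots$.
\end{enumerate}
For $j=\ell$ this proves the proposition, with $v_1=A_\ell+A_{\ell-1}$. For $j=1$, let $A_1$ be a summand that
carries step $1$, let $A_0$ be any other summand, and take $F=\emptyset$.

Assume the claim for some $j<\ell$. We keep $A_j$ unchanged. By (iii) and ($*$), it satisfies (iv) for $j+1$,
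and it does not carry step $j+1$. Put $B=A_{j-1}$. If $B$ carries step $j+1$, then we set $A_{j+1}=B$
and we are done. Otherwise that step is carried by a third summand $B'$. Choose a tight set $G$ of $B'$
with $L_{j-1}\subseteq G\subseteq L_j$. Then $F\subseteq G$. We replace $B,B'$ by the bases $C,C'$ of
Lemma~\ref{lem:greene}, and we set $A_{j+1}=C$.

The base $C$ agrees with $B$ on their common tight set $F$. By (O2), it carries the steps $j-1,j-3,\ldots$.
It agrees with $B'$ outside $G$. By (O1), the set $G$ is tight for $C$, and $C$ is $t$-adapted for all $t\ge j+1$.
By ($*$) and (O2), it carries every step $s>j$ that $B'$ carries. This includes step $j+1$.

The base $C'$ agrees with $B$ outside $G$. By (O1), it is $t$-adapted for all $t\ge j+1$.
Let $T$ be a tight set of $B$ with $L_j\subseteq T\subseteq L_{j+1}$. Then $T$ is tight for $C'$, and the two bases
agree outside $T$. By ($*$) and (O2), the base $C'$ carries every step $s>j+1$ that $B$ carries.
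Hence (i)--(iv) hold for $j+1$.
\end{proof}

\section{Price Ideals}\label{sec3}

An \emph{ideal} of $\Gamma$ is a subset $\cD$ with $\cD+\Gamma\subseteq\cD$. For $\tau\in\Gamma$, the \emph{colon}
$\cD:\tau$ is the ideal $\{v\in\Gamma: v+\tau\in\cD\}$. The ideal $\cD$ is \emph{generated in degree at most $g$}
if each of its elements can be written as $v_1+v_2$ with $v_1\in\cD$, $v_2\in\Gamma$ and $|v_1|\le g$.

To each $v\in\Gamma$ we attach the cone
\[
N(v)\;=\;\{\,p\in\RR^E\,:\,p_a\le p_b\ \text{ whenever } a\to_v b\,\}.
\]
This is the normal cone of $|v|P$ at $v$. It consists of the prices $p$ for which $v$ maximizes
$\langle p,\cdot\rangle$ on $|v|P$. By \eqref{eq:closure}, we have $N(v+v')=N(v)\cap N(v')$.

A \emph{price set} is a subset $\Pi\subseteq\RR^E$ defined by finitely many inequalities of the form
$p_a-p_b\le\gamma$ with $\gamma\in\RR$. Its \emph{price ideal} is
\[
\cD(\Pi)\;=\;\{\,v\in\Gamma\,:\,N(v)\cap\Pi=\emptyset\,\}.
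\]
Each $N(\tau)$ is a price set, and price sets are closed under intersection. Therefore every colon of a price
ideal is again a price ideal:
\begin{equation}\label{eq:colon}
\cD(\Pi):\tau\;=\;\cD\bigl(\Pi\cap N(\tau)\bigr).
\end{equation}
For instance, the single inequality $p_b-p_a\le-1$ gives the ideal $\{v: a\to_v b\}$.
Proposition~\ref{prop:two} says that this ideal is generated in degree at most two. The same is true in general.

\begin{theorem}\label{thm:price}
Every price ideal is generated in degree at most two.
\end{theorem}

\begin{proof}
Let $v\in\cD(\Pi)$ with $k=|v|\ge3$. We may assume $\Pi\neq\emptyset$, since otherwise $0\in\cD(\Pi)$.
Represent each inequality $p_a-p_b\le\gamma$ of $\Pi$ by an arc from $a$ to $b$ of length $\gamma$.
Represent each relation $a\to_v b$ by an arc of length zero, called a \emph{$v$-arc}.
A system of such inequalities is infeasible if and only if its digraph has a closed walk of negative length.

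As is usual in weighted matroid intersection, we choose a negative closed walk with the least number $s$ of $v$-arcs.
We have $s\ge1$ because $\Pi\ne\emptyset$. Let $a_j\to_v b_j$ be these arcs, in cyclic order with
$j\in\ZZ/s\ZZ$. Let $\ell_j$ be the length of the part of the walk from $b_j$ to $a_{j+1}$.
Then $\ell_1+\cdots+\ell_s<0$.

Call a pair $(i,j)$ a \emph{chord} if $i\ne j$ and $a_i\to_v b_j$. Following the walk from $b_j$ to $a_i$ and
returning along the chord gives a closed walk with fewer $v$-arcs. Hence
\begin{equation}\label{eq:chord}
\ell_j+\ell_{j+1}+\cdots+\ell_{i-1}\;\ge\;0\qquad\text{for every chord }(i,j).
\end{equation}
Suppose that $(i_1,i_2),(i_2,i_3),\ldots,(i_q,i_1)$ were all chords. The corresponding cyclic intervals in
\eqref{eq:chord} fit together and cover every index the same positive number of times. Adding the inequalities
would give $\ell_1+\cdots+\ell_s\ge0$, a contradiction. So the chords form an acyclic digraph.
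We can therefore renumber the $s$ arcs so that $a_i\to_v b_j$ implies $j\le i$.

Put $T_j=\cl_v(\{a_1,\ldots,a_j\})$ for $0\le j\le s$, and $T_{s+1}=E$. These sets form a chain of tight sets of $v$.
For $1\le j\le s$ we have $a_j,b_j\in T_j$ and $b_j\notin T_{j-1}$. This forces $a_j\notin T_{j-1}$.
Thus $v$ and all the points $v+e_{a_j}-e_{b_j}$ lie in the face $kP(f_1)\times\cdots\times kP(f_{s+1})$ given by (P2),
and the $j$-th exchange takes place within the $j$-th factor.

Apply Proposition~\ref{prop:two} in each of the first $s$ factors. In the last factor, split off any summand of degree two.
Concatenating these decompositions gives $v=v_1+v_2$ with $v_1,v_2\in\Gamma$, $|v_1|=2$ and
$a_j\to_{v_1}b_j$ for all $j$. Our negative closed walk exists for $v_1$ too, so $v_1\in\cD(\Pi)$.
\end{proof}

Price ideals are useful because they appear when we add the bases to an ideal one at a time.

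\begin{lemma}\label{lem:order}
For every base $B^*$ there is an ordering $B_1=B^*,B_2,\ldots,B_N$ of $\cB$ such that the ideals
$\cI_j=\{B_1,\ldots,B_j\}+\Gamma$ have the following property: $\cI_{j-1}:B_j$ is a price ideal for all $j\ge2$.
\end{lemma}

\begin{proof}
Set $w(x)=\langle\eta,x\rangle-\sum_{a\in E}(x_a-B^*_a)^2$. For small generic $\eta\in\RR^E$, the values of $w$ on $\cB$
are distinct, and the largest is $w(B^*)$. We order $\cB$ by decreasing value of $w$.

We need three results from discrete convex analysis \cite{Mur}. A separable convex function restricted to the
lattice points of an integral generalized permutohedron is M-convex \cite[Section 6.3]{Mur}.
A point $x$ minimizes an M-convex function $\phi$ if and only if $\phi(x)\le\phi(x+e_a-e_b)$ for all $a,b$
\cite[Theorem 6.26]{Mur}. A point in the domains of two M-convex functions $\phi_1,\phi_2$ minimizes $\phi_1+\phi_2$ if and
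only if, for some $p\in\RR^E$, it minimizes both $\phi_1-\langle p,\cdot\rangle$ and
$\phi_2+\langle p,\cdot\rangle$ \cite[Theorem 8.17]{Mur}.

Fix $B=B_j$. Let $\Pi$ be the set of $p$ for which $B$ maximizes $w+\langle p,\cdot\rangle$ on $\cB$.
By the first two results, $\Pi$ is the price set defined by
\[
p_a-p_b\;\le\;w(B)-w(B+e_a-e_b)\qquad\text{for all } a\to_B b.
\]
Given $v\in\Gamma$, let $\phi_1$ equal $-w$ on $\cB$, and let $\phi_2$ equal $0$ on the lattice points of the
generalized permutohedron $B+v-|v|P$. Both functions are $+\infty$ elsewhere.
By (P1), we have $v\notin\cI_{j-1}:B$ if and only if $B$ minimizes $\phi_1+\phi_2$.
By the third result, this holds if and only if $\Pi\cap N(v)\neq\emptyset$. Hence $\cI_{j-1}:B=\cD(\Pi)$.
\end{proof}

\section{Koszul Homology}\label{sec4}

In this section, $\Gamma$ is any affine semigroup that is graded and generated by its set $\cB$ of elements of degree one.
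As before, $S=\KK[x_B:B\in\cB]$. Let $\Lambda$ be the exterior algebra on symbols $\varepsilon_B$ for $B\in\cB$,
with the derivation $\partial$ given by $\partial\varepsilon_B=1$. A subset $\sigma\subseteq\cB$ determines a monomial
$\varepsilon_\sigma$ of homological degree $\#\sigma$ and an element $\bar\sigma=\sum_{B\in\sigma}B$ of $\Gamma$.
For an ideal $\cC\subseteq\Gamma$ and $u\in\ZZ\Gamma$, we consider the subcomplex
\[
K(u,\cC)\;=\;\operatorname{span}\,\{\,\varepsilon_\sigma\,:\,u-\bar\sigma\in\cC\,\}\;\subseteq\;\Lambda .
\]
It is the part of multidegree $u$ in the Koszul complex of the monomial ideal $\KK[\cC]$; compare \cite{BH}. Its homology is
\[
H_i(u,\cC)\;=\;\Tor_i^S(\KK[\cC],\KK)_u .
\]
The complex is zero unless $u\in\cC$, and $H_0(u,\cC)\ne0$ if and only if $u$ is a minimal generator of $\cC$.
Unions and intersections of ideals give sums and intersections of complexes, and $K(u,B+\cC)=K(u-B,\cC)$.
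A cycle $z\in K(u-B,\cC)$ is the boundary of $\varepsilon_B\wedge z\in K(u,\cC)$. Hence
\begin{equation}\label{eq:cone}
\text{the map }H_i(u-B,\cC)\to H_i(u,\cC)\text{ is zero for all } B\in\cB .
\end{equation}
All maps between such homology groups are induced by inclusions of subcomplexes of $\Lambda$.

\begin{theorem}\label{thm:vanishing}
Let $g\ge1$, and let $\fF$ be a family of ideals of $\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] Every member of $\fF$ is generated in degree at most $g$.
\item[(b)] If $\cD\in\fF$ and $\tau\in\Gamma$, then $\cD:\tau\in\fF$.
\item[(c)] For each $B^*\in\cB$ there is an ordering $B_1=B^*,B_2,\ldots,B_N$ of $\cB$ such that the ideals
$\cI_j=\{B_1,\ldots,B_j\}+\Gamma$ satisfy $\cI_{j-1}:B_j\in\fF$ for all $j\ge2$.
\end{enumerate}
If $\cC$ is an intersection of $m\ge0$ members of $\fF$, then
\begin{equation}\label{eq:vanishing}
H_i(u,\cC)=0\qquad\text{whenever}\quad |u|>gm+(g+2)\,i .
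\end{equation}
Moreover, $t_i(\KK[\Gamma])\le(g+2)\,i-1$ for all $i\ge1$.
\end{theorem}

The hypotheses resemble the generalized Koszul filtrations of Conca, De Negri and Rossi \cite{CDR}.
The difference is that a member of $\fF$ need not be obtainable from a smaller member by adding one generator.
We make up for this with the next lemma, which moves a cycle into a smaller ideal.
Its proof is a double complex argument in the style of Dowker \cite{Dow}.

\begin{lemma}\label{lem:push}
Let $\cC,\cD$ be ideals of $\Gamma$, let $v\in\cD$, and let $i\ge1$. Suppose that
\[
H_{i-s}\bigl(v-\tau,\ \cC\cap(\cD:\tau)\bigr)=0\qquad\text{for all }\tau\in\Gamma\text{ of degree } s\in\{1,\ldots,i\}.
\]
Then the map $H_i(v,\cC\cap\cD)\to H_i(v,\cC)$ is surjective.
\end{lemma}

\begin{proof}
Consider the following subcomplex of the tensor product $\Lambda\otimes\Lambda$:
\[
W\;=\;\operatorname{span}\,\{\,\varepsilon_\sigma\otimes\varepsilon_\rho\,:\,v-\bar\sigma-\bar\rho\in\cC\ \text{ and }\ v-\bar\rho\in\cD\,\}.
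\]
The sets $\sigma$ and $\rho$ may overlap. Multiplication in $\Lambda$ is a chain map $\mu:W\to K(v,\cC)$.
Since $v\in\cD$, the chain map $z\mapsto z\otimes1$ takes $K(v,\cC)$ into $W$. It is a section of $\mu$,
so $\mu$ is surjective on homology.

Let $W_s$ be the subcomplex spanned by the monomials with $\#\sigma\le s$. Then $W_0=1\otimes K(v,\cC\cap\cD)$,
and $\mu$ restricts to the inclusion of $K(v,\cC\cap\cD)$ in $K(v,\cC)$. For $s\ge1$, the quotient $W_s/W_{s-1}$
is the direct sum of the complexes $K\bigl(v-\bar\sigma,\,\cC\cap(\cD:\bar\sigma)\bigr)$ with $\#\sigma=s$,
shifted up by $s$. Our hypothesis gives $H_i(W_s/W_{s-1})=0$ for all $s\ge1$, and hence $H_i(W/W_0)=0$.
So $H_i(W_0)\to H_i(W)$ is surjective. Composing with $\mu$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We prove \eqref{eq:vanishing} by induction on $i$, for all $m$ at once.

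For $i=0$ we must show that $\cC$ is generated in degree at most $gm$. This is clear for $m=0$, where $\cC=\Gamma$.
Otherwise let $u\in\cC=\cC'\cap\cD$, where $\cD\in\fF$ and $\cC'$ is an intersection of $m-1$ members.
By induction on $m$, we can write $u=\tau+v$ with $\tau\in\cC'$, $v\in\Gamma$ and $|\tau|\le g(m-1)$.
Then $v\in\cD:\tau$. By (a) and (b), we have $v=v_1+v_2$ with $v_1\in\cD:\tau$, $v_2\in\Gamma$ and $|v_1|\le g$.
The summand $\tau+v_1$ of $u$ lies in $\cC$ and has degree at most $gm$.

Now let $i\ge1$, and fix $u\in\cC$ with $|u|>gm+(g+2)i$. Let $\cC'$ be any intersection of $m$ members of $\fF$,
let $\cD\in\fF$, and let $v\in\cD$ have degree $|u|-1$. We claim that
\begin{equation}\label{eq:step}
H_{i-1}(v,\cC'\cap\cD)=0\qquad\text{and}\qquad H_i(v,\cC'\cap\cD)\to H_i(v,\cC')\ \text{ is surjective.}
\end{equation}
The first assertion holds by induction, because $|v|>g(m+1)+(g+2)(i-1)$. For the second, note that
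$\cC'\cap(\cD:\tau)$ is an intersection of $m+1$ members of $\fF$, and that
\[
|v|-s\;>\;gm+(g+2)i-1-s\;\ge\;g(m+1)+(g+2)(i-s)\qquad\text{for all } s\ge1 .
\]
So the induction hypothesis allows us to apply Lemma~\ref{lem:push}. This proves \eqref{eq:step}.

Since $|u|>gm$, the element $u$ is not a minimal generator of $\cC$. Choose $B^*\in\cB$ with $u-B^*\in\cC$,
and order $\cB$ as in (c). We shall show that all maps in the following sequence are surjective:
\begin{equation}\label{eq:sequence}
H_i(u-B^*,\cC)\longrightarrow H_i(u,\cC\cap\cI_1)\longrightarrow\cdots\longrightarrow H_i(u,\cC\cap\cI_N)\longrightarrow H_i(u,\cC).
\end{equation}
Their composition is zero by \eqref{eq:cone}, so this will prove \eqref{eq:vanishing}.

\emph{The last map.} We have $\cI_N=\Gamma\setminus\{0\}$ and $|u|>i$. Hence the two complexes agree in
homological degrees up to $i$, and the map is surjective.

\emph{The middle maps.} Fix $j\ge2$, and put $v=u-B_j$, $\,\cC'=\cC:B_j$ and $\cD=\cI_{j-1}:B_j$.
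By (b) and (c), the ideal $\cC'$ is an intersection of $m$ members of $\fF$, and $\cD\in\fF$.
The ideal $\cC\cap\cI_j$ is the union of $\cC\cap\cI_{j-1}$ and $B_j+\cC'$.
These two ideals meet in $B_j+(\cC'\cap\cD)$. We obtain a Mayer--Vietoris sequence
\begin{equation}\label{eq:mv}
H_i(u,\cC\cap\cI_{j-1})\oplus H_i(v,\cC')\longrightarrow H_i(u,\cC\cap\cI_j)\longrightarrow H_{i-1}(v,\cC'\cap\cD).
\end{equation}
If $v\notin\Gamma$, then both terms involving $v$ vanish. If $v\in\Gamma$, then $v\in\cD$, because
$u\in\cI_1\subseteq\cI_{j-1}$. Now \eqref{eq:step} says that the right-hand term vanishes, and that every class in
$H_i(v,\cC')$ is represented by a cycle in $K(v,\cC'\cap\cD)\subseteq K(u,\cC\cap\cI_{j-1})$.
In both cases, $H_i(u,\cC\cap\cI_{j-1})\to H_i(u,\cC\cap\cI_j)$ is surjective.

\emph{The first map.} Put $v=u-B^*$, so that $K(u,\cC\cap\cI_1)=K(v,\cC:B^*)$.
Write $\cC=\cD_1\cap\cdots\cap\cD_m$ with $\cD_l\in\fF$, and define
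\[
\cC_l\;=\;\cD_1\cap\cdots\cap\cD_l\cap(\cD_{l+1}:B^*)\cap\cdots\cap(\cD_m:B^*)\qquad\text{for } 0\le l\le m .
\]
Each $\cC_l$ is an intersection of $m$ members of $\fF$. We have $\cC_0=\cC:B^*$ and $\cC_m=\cC$.
Also $\cC_l=\cC_{l-1}\cap\cD_l$, since $\cD_l\subseteq\cD_l:B^*$. Our choice of $B^*$ ensures $v\in\cD_l$.
By \eqref{eq:step}, each map $H_i(v,\cC_l)\to H_i(v,\cC_{l-1})$ is surjective.
The first map in \eqref{eq:sequence} is their composition. This completes the proof of \eqref{eq:vanishing}.

It remains to gain one degree for $\cC=\Gamma$. Let $i\ge1$ and $|u|\ge(g+2)i$, and fix any ordering as in (c).
In \eqref{eq:mv} we now have $\cC'=\Gamma$ and $|v|>g+(g+2)(i-1)$. So $H_{i-1}(v,\cD)=0$, by \eqref{eq:vanishing} with $m=1$.
By induction on $j$, the group $H_i(u,\cI_N)$ is spanned by the images of the groups $H_i(u-B_j,\Gamma)$.
These map to zero in $H_i(u,\Gamma)$, by \eqref{eq:cone}. Since $|u|>i$, the map $H_i(u,\cI_N)\to H_i(u,\Gamma)$
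is surjective. We conclude that $H_i(u,\Gamma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem~\ref{thm:vanishing} to the family of price ideals, with $g=2$. Property (a) is
Theorem~\ref{thm:price}, property (b) is \eqref{eq:colon}, and property (c) is Lemma~\ref{lem:order}.
\end{proof}

\section{Dilates and Matroid Models}\label{sec5}

Let $R$ be a standard graded $\KK$-algebra, and let $t^R_n(\KK)$ be the largest degree that occurs in $\Tor^R_n(\KK,\KK)$.
The \emph{Backelin rate} of $R$ is $\,\sup_{n\ge2}\,(t_n^R(\KK)-1)/(n-1)$.
We write $R^{(c)}$ for the $c$-th Veronese subring. By (P1), we have $(R_P)^{(c)}=R_{cP}$.
Thus Corollary~\ref{cor:koszul} follows from Theorem~\ref{thm:main} and the next statement, which assembles known results.

\begin{proposition}\label{prop:veronese}
Suppose that $R=S/I$ satisfies $t_i(R)\le4i-1$ for all $i\ge1$. Then $t_n^R(\KK)\le4n-5$ for all $n\ge2$.
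For every $c\ge4$, the ring $R^{(c)}$ is Koszul and satisfies property $N_c$.
\end{proposition}

\begin{proof}
Let $N$ be the number of variables of $S$. The graded form of Serre's inequality
\cite[Proposition 3.3.2]{Avr} is the coefficientwise bound
\[
\sum_{n,k}\dim\Tor^R_n(\KK,\KK)_k\;y^kz^n\;\preceq\;
\frac{(1+yz)^N}{1-\sum_{i\ge1}\sum_k\dim\Tor^S_i(R,\KK)_k\;y^kz^{i+1}}\,.
\]
Each monomial $y^kz^{i+1}$ in the sum in the denominator has $k\le4(i+1)-5$. A monomial $y^kz^n$ on the right
is a product of such monomials and a power of $yz$. Hence it has $k\le 4n-5$ or $k=n$.
This proves the first assertion, and it shows that the rate is at most $4$.

Backelin \cite{Bac} proved that $R^{(c)}$ is Koszul whenever $c$ is at least the rate of $R$.
Bruns, Conca and R\"omer \cite[Theorem 5.2]{BCR} proved that, for $c\ge\sup_i t_i(R)/i$,
the ring $R^{(c)}$ satisfies $N_p$ whenever $S^{(c)}$ does. Finally, $S^{(c)}$ satisfies $N_c$
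by Green's theorem, which holds over every field; see \cite{BCR}.
\end{proof}

For the two dilates not covered by Corollary~\ref{cor:koszul}, our method gives the following.

\begin{corollary}
For all $c\ge2$ and $i\ge1$ we have $t_i(R_{cP})\le3i-1$. In particular, the toric ideal of $cP$ is generated by quadrics.
\end{corollary}

\begin{proof}
A lattice point of $kcP$ has the same tight sets whether we regard it in degree $k$ for $cP$ or in degree $kc$ for $P$.
So the price ideals of $cP$ are the restrictions of those of $P$. By Theorem~\ref{thm:price}, a nonzero element of such an ideal
is a sum of bases of $P$, two of which add up to an element of $\cD(\Pi)$. Together with $c-2$ further summands,
these two form a base of $cP$ that lies in $\cD(\Pi)$. Hence Theorem~\ref{thm:vanishing} applies to $cP$ with $g=1$.
\end{proof}

We now return to marginal independence.

\begin{corollary}\label{cor:model}
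Let $\Sigma$ be the complex of independent sets of a loopless matroid on $\{1,\ldots,n\}$, and let $d_1,\ldots,d_n\ge2$.
The homogeneous coordinate ring of the model $\mathcal{M}_\Sigma$ satisfies $t_i\le4i-1$ for all $i\ge1$.
Its $c$-th Veronese subring is Koszul and satisfies $N_c$ for all $c\ge4$.
\end{corollary}

\begin{proof}
Replace each element $j$ of the matroid by $d_j-1$ parallel copies. Let $E'$ be the new ground set,
and let $r$ be the new rank function. By the toric representation in \cite[Section 3]{BPS}, the relevant M\"obius
coordinates correspond to the independent subsets $A\subseteq E'$. The ideal of $\mathcal{M}_\Sigma$ is generated by
the toric ideal of the map $q_A\mapsto\lambda\prod_{a\in A}\theta_a$. The other M\"obius coordinates are free
variables, and they do not affect the Betti numbers.

Put $E=E'\cup\{0\}$. Define $f(X)=r(X)$ if $0\notin X$, and $f(X)=r(E')$ if $0\in X$. This function is submodular.
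The lattice points of $P(f)$ are the indicator vectors of the independent sets $A$, extended by the coordinate
$x_0=r(E')-\#A$. So the toric ideal above is that of $P(f)$. Now apply Theorem~\ref{thm:main} and
Proposition~\ref{prop:veronese}.
\end{proof}

\begin{example}[Random graphs]
Let $\Sigma$ be the complex of forests in the complete graph $K_s$. Its binary model is the random graph model
of \cite[Section 4]{BPS}. The rank $s-1$ and the dimension $\binom{s}{2}$ of the polytope grow with $s$.
The Gr\"obner bound of \cite{Erc} gives $t_i=O(s^2 i)$, and the Koszul bound of \cite{BGT} needs the
dilation factor $\binom{s}{2}$. By Corollary~\ref{cor:model}, we have $t_2\le7$, $t_3\le11$, and so on, and the fourth
dilate is Koszul, for every $s$. The same bounds hold for all state spaces in Example~\ref{ex:cycle}. \hfill$\triangle$
\end{example}

We close with the problems that remain. The slope $4$ in Theorem~\ref{thm:main} is the number $g+2$ in
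Theorem~\ref{thm:vanishing}. Example~\ref{ex:fano} shows that $g=2$ is optimal for price ideals.
Can the slope be lowered nonetheless? The bound $t_i\le2i+1$ would make every proper dilate Koszul,
by the argument of Proposition~\ref{prop:veronese}. The questions of White and of Herzog and Hibi for $P$ itself
ask for more, beginning with the vanishing of $H_1(u,\Gamma)$ in degree $|u|=3$.

Theorem~\ref{thm:vanishing} uses neither submodularity nor normality. It applies to the marginal independence model of any
simplicial complex, with some value of $g$. By \cite[Section 4]{BPS}, this value is unbounded already for graphs.
Which families of complexes, other than matroids, admit a uniform value of $g$?

\end{document}
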